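\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Mean Ergodic Theorem for convolution powers in uniformly convex Banach spaces, and the complete mixing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the averages of an isometric representation on a uniformly convex Banach space, taken with respect to the convolution powers of an ergodic and strictly aperiodic probability measure, converge in norm. We then show that neither ergodicity nor uniform convexity can be dropped. This gives negative answers to the iterates problem for unitary representations and to the complete mixing problem for random walks on locally compact groups.
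\end{abstract}

\section{Introduction}

Throughout, $G$ is a locally compact second countable group with a left Haar measure, and $\mu$ is a Borel probability measure on $G$ with support $S$ and convolution powers $\mu^n$. A {\em representation} $\pi$ of $G$ on a Banach space $X$ is a strongly continuous action by linear isometries. Its {\em $\mu$-average} is the contraction
\[
Tx:=\int_G\pi(g)x\,d\mu(g),\qquad\text{for which}\qquad T^nx=\int_G\pi(g)x\,d\mu^n(g).
\]
The Ces\`aro means of $T$ are covered by a classical result of Garrett Birkhoff.

\begin{theorem}\cite{Bir}\label{birkhoff}
If $T$ is a linear contraction of a uniformly convex Banach space, then $\frac1n\sum_{k<n}T^k$ converges strongly to a projection $P$ onto the fixed space of $T$, and $PT=P$.
\end{theorem}

We are concerned with the convergence of the powers $T^n$ themselves. The measure $\mu$ is {\em adapted} if $S$ generates a dense subgroup. It is {\em strictly aperiodic} if $S$ lies in no coset of a proper closed normal subgroup. Let $L^1_0(G)$ be the space of integrable functions with integral zero. Then $\mu$ is called
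\begin{itemize}
\item {\em ergodic} if $\|\frac1n\sum_{k<n}\mu^k*f\|_1\to0$ for all $f\in L^1_0(G)$;
\item {\em completely mixing} if $\|\mu^n*f\|_1\to0$ for all $f\in L^1_0(G)$.
\end{itemize}
Two long-standing problems ask whether periodicity is the only reason why Ces\`aro means are needed.

\medskip
\noindent{\bf The iterates problem} (see \cite{DL,JRT,LW3,J2}). If $\mu$ is adapted and strictly aperiodic, does $T^n$ converge strongly for every unitary representation?

\medskip
\noindent{\bf The complete mixing problem} (see \cite{Ros,LW1,J1}). Is every ergodic and strictly aperiodic measure completely mixing?

\medskip
The second problem has a positive answer for abelian groups \cite{Fog}, for spread-out measures \cite{Gla}, for recurrent walks \cite{LW2} and for groups with small invariant neighbourhoods \cite{J1}. Its analogue for the operator norm is treated in \cite{GJR}. Concerning the first problem, Lin and Wittmann proved that $T^n$ always converges weakly \cite{LW3}, and that it converges strongly when $\mu\times\mu$ is ergodic on $G\times G$ \cite{LW2}. The case of the regular representation is the concentration function problem, solved by Jaworski, Rosenblatt and Willis \cite{JRW}. Further classes of groups and measures are treated in \cite{DL,JRT,J2}. To our knowledge, both problems have remained open in general.

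Our starting point is the analysis of Birkhoff's proof by Kohlenbach and Leu\c stean \cite{KL}, later used by Avigad and Rute \cite{AR} to count fluctuations. One chooses an average whose norm is almost minimal and writes a later average as a mean of its translates. The norm has no room left to fall, so uniform convexity forces the translates to be close together. Here we run this argument along the paths of the random walk. It yields strong convergence for ergodic, strictly aperiodic measures in every uniformly convex space. It also shows what a divergent orbit must look like, and we construct one in Hilbert space. Finally, a quadratic form of the same convexity estimate proves the ergodicity of a strictly aperiodic measure that is not completely mixing. Thus both problems have negative answers.

\section{Main results}

We describe uniform convexity of $X$ by a {\em modulus} $\eta:(0,2]\to(0,1]$: any two vectors of the unit ball at distance at least $\eps$ have a midpoint of norm at most $1-\eta(\eps)$. Uniformly convex spaces are reflexive, by the Milman--Pettis theorem.

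Our first result requires no regularity or moment condition on $\mu$ and no structural assumption on $G$.

\begin{theorem}\label{main}
Let $\mu$ be ergodic and strictly aperiodic, and let $\pi$ be a representation of $G$ on a uniformly convex Banach space $X$. Then, for every $x\in X$, the sequence $T^nx$ converges in norm to the $G$-invariant vector $Px$.
\end{theorem}

\begin{remark}
Ergodicity of $\mu\times\mu$ implies both hypotheses on $\mu$. So Theorem \ref{main} extends the theorem of \cite{LW2} quoted above with respect to the measure as well as the space. It also covers strongly continuous linear actions with $\sup_g\|\pi(g)\|=C<\infty$, because $\sup_g\|\pi(g)x\|$ is then an equivalent invariant norm with modulus $\eta(\eps/C)$.
\end{remark}

The next theorem shows that ergodicity cannot be omitted, and settles the iterates problem. Note that a measure with full support is adapted and strictly aperiodic.

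\begin{theorem}\label{iterates}
There are a totally disconnected group $G$, a probability measure $\mu$ with support $G$, and a representation of $G$ on a separable Hilbert space, real or complex, with the following property. For every $\eps>0$ there is an orthonormal sequence $(\zeta_m)_{m\ge0}$ such that
\[
\|T^m\zeta_0-\zeta_m\|\le\eps\qquad\text{for all }m\ge0.
\]
In particular, $T^m$ does not converge strongly.
\end{theorem}

The same failure occurs for measure-preserving actions, the setting of \cite{JRT}.

\begin{corollary}
For these $G$ and $\mu$ there are an ergodic probability-preserving action of $G$ and a function $f\in L^2$ such that $\int f\circ g^{-1}\,d\mu^n(g)$ does not converge in $L^2$.
\end{corollary}

\begin{proof}
Take the real representation. By Lemma \ref{weak} below, $T^n$ converges strongly on the closed span of the finite-dimensional invariant subspaces. So it fails to converge on the orthogonal complement. That complement has no nonzero finite-dimensional invariant subspace. Its Gaussian action is therefore ergodic, and contains it as a subrepresentation of $L^2$ (see \cite[Appendix A.7]{BHV}).
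\end{proof}

Our last theorem settles the complete mixing problem. It shows that Theorem \ref{main} is false for the left regular representation on $L^1_0(G)$.

\begin{theorem}\label{mixing}
Let $G=\big(\F_5((t))\rtimes\Z\big)\times\Z^2$, where $1\in\Z$ acts by multiplication by $t$. There is a probability measure on $G$, supported on nine points, which is ergodic and strictly aperiodic but not completely mixing.
\end{theorem}

\begin{remark}
This group is compactly generated and metabelian. Some authors define ergodicity and mixing by means of $f*\mu^n$. The image of our measure under $g\mapsto g^{-1}$ is a counterexample for that convention.
\end{remark}

\section{Technical lemmas}

The first lemma adapts the Claim in \cite[Section 4]{KL} to convolution powers. Uniform convexity was already applied to such powers in \cite{DL}.

\begin{lemma}\label{convex}
Let $\pi$ be a representation on a uniformly convex space with modulus $\eta$. Let $b>0$, $\|x\|\le b$ and $x_n:=T^nx$.
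\begin{itemize}
\item[(i)] Let $0<\eps\le2b$ and $\gamma:=\frac{\eps^2}{16b}\,\eta\left(\frac{\eps}{2b}\right)$. If $\|x_n\|\le\|x_{n+k}\|+\gamma$, then
\[
\int\|\pi(g)x_n-x_{n+k}\|\,d\mu^k(g)\le\eps.
\]
\item[(ii)] The numbers $\eps_n:=\sup_{k\ge0}\int\|\pi(g)x_n-x_{n+k}\|\,d\mu^k(g)$ tend to $0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $g,g'$ be independent with law $\mu^k$, and put $Y:=\pi(g)x_n$ and $Y':=\pi(g')x_n$. Both vectors have norm $\|x_n\|$ and mean $x_{n+k}$. Let $p$ be the probability of the event $\|Y-Y'\|\ge\eps/2$. On this event $\|x_n\|\ge\eps/4$, and so
\[
\left\|\tfrac12(Y+Y')\right\|\le\|x_n\|\left(1-\eta\left(\tfrac{\eps}{2b}\right)\right)\le\|x_n\|-\tfrac\eps4\,\eta\left(\tfrac{\eps}{2b}\right).
\]
Taking means gives $\|x_{n+k}\|\le\|x_n\|-p\,\frac\eps4\eta(\frac\eps{2b})$, whence $p\le\frac{\eps}{4b}$. Therefore
\[
\E\|Y-x_{n+k}\|\le\E\|Y-Y'\|\le\eps/2+2bp\le\eps.
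\]
(ii) The norms $\|x_n\|$ decrease, so they are eventually within $\gamma$ of their infimum. From then on (i) applies to every $k$.
\end{proof}

For unitary representations the next lemma is in \cite{LW3}. We include a proof of the version needed here.

\begin{lemma}\label{weak}
Let $\mu$ be adapted and strictly aperiodic, and let $X$ be uniformly convex. Then $T^nx$ converges weakly to $Px$, and $Px$ is $G$-invariant.
\end{lemma}

\begin{proof}
Let $z$ be the weak limit of a subsequence of $x_n=T^nx$. For independent $g,g'$ with law $\mu^k$, and $n\ge k$, we have
\[
\E\|\pi(g^{-1}g')x_n-x_n\|\le2\eps_n,\qquad \E\|\pi(g{g'}^{-1})x_n-x_n\|\le2\eps_{n-k}.
\]
By weak lower semicontinuity of the norm and Fatou's lemma, $g^{-1}g'$ and $g{g'}^{-1}$ fix $z$ almost surely. By continuity they do so for all $g,g'\in S^k$.

Fix $a\in S$. It follows that $z$ is fixed by the closed subgroup $N$ generated by the elements $a^k(a^{-1}s)a^{-k}$, where $k\in\Z$ and $s\in S$. This subgroup is normalized by $a$ and contains $a^{-1}S$. Hence it is normalized by $S$, and so by $G$. Since $S\subseteq aN$, strict aperiodicity gives $N=G$.

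Thus $z$ is $G$-invariant and $z=Pz$. Moreover $Pz=Px$, because $Px_n=Px$ for all $n$. Reflexivity completes the proof.
\end{proof}

The remaining lemmas are standard. Let $J_\mu$ be the closure of the subspace $\{f-\mu*f: f\in L^1(G)\}$. It is contained in $L^1_0(G)$ and is invariant under right translations.

\begin{lemma}\label{ergodic}
\begin{itemize}
\item[(i)] $\frac1n\sum_{k<n}\mu^k*f\to0$ if and only if $f\in J_\mu$. In particular, $\mu$ is ergodic if and only if $J_\mu=L^1_0(G)$.
\item[(ii)] A function $h\in L^\infty(G)$ annihilates $J_\mu$ if and only if it is {\em harmonic}, that is, $h(g)=\int h(sg)\,d\mu(s)$ almost everywhere.
\item[(iii)] If $\mu$ is ergodic, then bounded continuous harmonic functions are constant, and $\mu$ is adapted.
\end{itemize}
\end{lemma}

\begin{proof}
The Ces\`aro means of $f-\mu*f$ telescope, and $f$ differs from each of its own Ces\`aro means by an element of $J_\mu$. This proves (i). Part (ii) is Fubini's theorem, and the first assertion of (iii) follows. For the second, let $H$ be the closed subgroup generated by $S$. Every bounded continuous function on $H\backslash G$ lifts to a harmonic function, so $H=G$.
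\end{proof}

\begin{lemma}\label{forms}
Let $R=\F_q[[t]]$, let $\Sigma$ be a finite set, and let $c=(c_s)_{s\in\Sigma}$ be Haar distributed in $R^\Sigma$. Let $L,L'$ be linear forms in $c$ with coefficients in $R$.
\begin{itemize}
\item[(i)] If $t^v$ is the highest power of $t$ dividing all coefficients of $L$, then $L(c)$ is Haar distributed in $t^vR$.
\item[(ii)] If the coefficient of $c_a$ is a unit in $L$ and is zero in $L'$, then $L(c)$ and $L'(c)$ are independent.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), $L:R^\Sigma\to t^vR$ is a continuous surjective homomorphism of compact groups. In (ii), $L(c)$ is Haar distributed in $R$ conditionally on $(c_s)_{s\ne a}$.
\end{proof}

We also use the following classical facts from \cite[Sections 7 and 24]{Spi}. Part (iii) is the Choquet--Deny theorem for $\Z^d$.

\begin{lemma}\label{lattice}
Let $(Z_n)$ be a random walk on $\Z^d$, starting at $0$, whose step distribution has finite support $A$.
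\begin{itemize}
\item[(i)] If $A-A$ generates $\Z^d$, then $\sup_z\Prob(Z_n=z)\le C(n+1)^{-d/2}$.
\item[(ii)] If, in addition, the steps have mean zero, then $n^{d/2}\,\Prob(Z_n=z)$ has a positive limit for every $z$.
\item[(iii)] If $A$ generates the group $\Z^d$, then all bounded harmonic functions are constant.
\end{itemize}
\end{lemma}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{ergodic}(iii), $\mu$ is adapted, so Lemma \ref{weak} applies. Replacing $x$ by $x-Px$, we may assume that $x_n:=T^nx$ tends weakly to $0$. Restricting to the closed span of the orbit of $x$, we may assume that $X$ is separable. Suppose, for a contradiction, that
\[
\rho:=\lim_n\|x_n\|>0.
\]

Let $\omega=(g_1,g_2,\ldots)$ have law $\mu^{\otimes\N}$, let $\sigma$ be the shift, and put $W_n:=g_n\cdots g_1$. For $j\in\Z$ and $n\ge\max(0,-j)$, the definition of $\eps_n$ gives
\[
\E\big\|\pi(W_{n+k})^{-1}x_{n+k+j}-\pi(W_n)^{-1}x_{n+j}\big\|\le\eps_{n+j}\qquad(k\ge0).
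\]
By Lemma \ref{convex}(ii), the limits
\[
M_j:=\lim_n\pi(W_n)^{-1}x_{n+j}\qquad(j\in\Z)
\]
therefore exist in the space of integrable $X$-valued random variables. For $j\ge0$ they satisfy $\E\|M_j-x_j\|\le\eps_j$. Almost surely, for all $j\in\Z$ and $k\ge1$, we have $\|M_j\|=\rho$ and
\begin{align}
M_j(\omega)&=\pi(g_1)^{-1}M_{j+1}(\sigma\omega),\label{cocycle}\\
\|M_{j+k}-M_j\|&=d(k):=\lim_n\|x_{n+k}-x_n\|.\label{distance}
\end{align}
The last limit exists because $T$ is a contraction.

\medskip
\noindent{\bf Claim 1:} $\inf_{k\ge1}d(k)>0$.

\smallskip
\noindent{\bf Proof of claim:} We have $d(k)\ge\|x_{n+k}-x_n\|-\eps_n-\eps_{n+k}$. Since $x_{n+k}\to0$ weakly as $k\to\infty$, this gives $\liminf_kd(k)\ge\|x_n\|-\eps_n$ for every $n$. Hence $\liminf_kd(k)\ge\rho$. By (\ref{distance}) we have $d(mk)\le m\,d(k)$, so no $d(k)$ vanishes. This proves the claim.

\medskip
\noindent{\bf Claim 2:} There is a non-random $G$-invariant set $Z\subseteq X\times X$ such that, almost surely, $\{(M_j,M_{j+1}):j\in\Z\}=Z$.

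\smallskip
\noindent{\bf Proof of claim:} For $y,y'\in X$ put
\[
\Phi(y,y';\omega):=\inf_{j\in\Z}\big(\|M_j(\omega)-y\|+\|M_{j+1}(\omega)-y'\|\big),\qquad \varphi(y,y'):=\E\,\Phi(y,y';\cdot).
\]
Both functions are Lipschitz in $(y,y')$. By (\ref{cocycle}), almost surely,
\[
\Phi(y,y';\omega)=\Phi\big(\pi(W_n)y,\pi(W_n)y';\sigma^n\omega\big)\qquad\text{for all }y,y',n.
\]
The case $n=1$ shows that the bounded continuous function $g\mapsto\varphi(\pi(g)y,\pi(g)y')$ is harmonic. By ergodicity, $\varphi$ is $G$-invariant. The same identity then gives
\[
\E\big[\Phi(y,y';\cdot)\mid g_1,\ldots,g_n\big]=\varphi(y,y')\qquad\text{for all }n.
\]
By martingale convergence, $\Phi(y,y';\omega)=\varphi(y,y')$ almost surely. Since $X$ is separable, this holds almost surely for all $y,y'$ at once.

By Claim 1, the set $\{(M_j,M_{j+1}):j\in\Z\}$ is closed, so it is the zero set of $\Phi(\cdot,\cdot;\omega)$. Thus $Z:=\{\varphi=0\}$ is as claimed.

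\medskip
Using one typical $\omega$, write $Z=\{(z_j,z_{j+1}):j\in\Z\}$, where the $z_j$ are uniformly separated. Each $\pi(g)$ permutes the $z_j$ and sends successors to successors. Hence there is a homomorphism $\chi:G\to\Z$ with
\[
\pi(g)z_j=z_{j+\chi(g)}.
\]
It is continuous, because the $z_j$ are separated and $\pi$ is strongly continuous.

In the same way, Claim 2 gives $M_j(\omega)=z_{j+\tau(\omega)}$ for an integer-valued random variable $\tau$. Now (\ref{cocycle}) reads
\[
\tau(\omega)=\tau(\sigma\omega)+\big(1-\chi(g_1)\big).
\]
The two summands are independent, and $\tau\circ\sigma$ has the same law as $\tau$. The characteristic function of $\tau$ is nonzero near $0$, so that of $1-\chi(g_1)$ equals $1$ near $0$. Therefore $\chi(g_1)=1$ almost surely.

Thus $S\subseteq\chi^{-1}(1)$, which is a coset of the proper closed normal subgroup $\ker\chi$. This contradicts strict aperiodicity. Hence $\rho=0$. \qed

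\section{Proof of Theorem \ref{iterates}}\label{sec-iterates}

By Lemma \ref{convex}, a divergent orbit has to be moved almost deterministically by the random walk. We arrange this by passing a vector slowly from one finite cycle to the next. The device is Berg's gradual exchange technique \cite{Berg}.

Let $H$ have the orthonormal basis $\{v_n,w_n:n\ge1\}$. Put $I_{-1}:=\emptyset$ and, for $k\ge0$,
\[
I_k:=\{2^k,\ldots,2^{k+1}-1\},\qquad \alpha_k:=\frac{\pi}{2^{k+1}},\qquad p_k:=\frac1{(k+3)^2}.
\]
Let $B_k$ be the list of the $w_n$ with $n\in I_{k-1}$, followed by the $v_n$ with $n\in I_k$, each in increasing order. These lists partition the basis. We define two families of isometries:
\begin{itemize}
\item $u_k$ moves each member of $B_k$ cyclically to the next one and fixes the other basis vectors;
\item $r_k$ rotates the plane of $v_n,w_n$ by the angle $\alpha_k/p_k$, in the direction from $v_n$ to $w_n$, for every $n\in I_k$, and fixes the other basis vectors.
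\end{itemize}

Let $D$ be the countable group generated by all $u_k$ and $r_k$. Let $K_m:=\prod_{k\ge m}\langle u_k\rangle$ be the full direct product, acting block by block, and put $K:=K_0$.

Every $d\in D$ fixes all but finitely many basis vectors, so it commutes with $K_m$ for large $m$. Also $K=(D\cap K)K_m$ for every $m$. Hence $K$ normalizes $D$, and
\[
G:=DK
\]
is a group in which each element commutes with $K_m$ for all large $m$. The subgroups $K_m$ therefore form a neighbourhood base at $1$ for a Hausdorff group topology on $G$, and $K$ is a compact open subgroup of countable index. So $G$ is locally compact, second countable and totally disconnected, and $D$ is dense in $G$. The action on $H$ is strongly continuous, because each basis vector has an open stabilizer.

Let $u:=\prod_ku_k\in K$. For $n=2^k+j\in I_k$ put
\[
\xi_n:=\cos(j\alpha_k)\,v_n+\sin(j\alpha_k)\,w_n,
\]
and let $\xi_n'$ be the same vector with the angle $(j+1)\alpha_k$ in place of $j\alpha_k$. The $\xi_n$ are orthonormal, and
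\begin{equation}\label{advance}
u\xi_n'=\xi_{n+1}.
\end{equation}
Indeed, if $n+1\in I_k$, then $uv_n=v_{n+1}$ and $uw_n=w_{n+1}$. If $n=\max I_k$, then $\xi'_n=w_n$ and $uw_n=v_{n+1}=\xi_{n+1}$.

For each $d\in D$, the sum $\ell(d):=\sum_n\|d\xi_n-\xi_n\|$ is finite. Since $\sum_kp_k<1$, we can choose numbers $q_d>0$ with
\[
\sum_kp_k+\sum_{d\in D}q_d=1,\qquad\sum_{d\in D}q_d\,\ell(d)<\infty.
\]
Define
\[
\mu:=\sum_kp_k\,\delta_{ur_k}+\sum_{d\in D}q_d\,\delta_{ud}.
\]
Its support is $\overline{uD}=G$.

Let $n\in I_k$. Then $r_l\xi_n=\xi_n$ for $l\ne k$, so (\ref{advance}) gives
\[
u^{-1}(T\xi_n-\xi_{n+1})=\big[\xi_n+p_k(r_k\xi_n-\xi_n)-\xi_n'\big]+\sum_dq_d(d\xi_n-\xi_n).
\]
The vector in square brackets has norm
\[
\big|1+p_k(e^{i\alpha_k/p_k}-1)-e^{i\alpha_k}\big|\le\frac{\alpha_k^2}{2p_k}+\frac{\alpha_k^2}2\le\frac{\alpha_k^2}{p_k},
\]
since the first-order terms cancel. Consequently
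\[
\sum_{n\ge1}\|T\xi_n-\xi_{n+1}\|\le\sum_{k\ge0}\frac{2^k\alpha_k^2}{p_k}+\sum_dq_d\,\ell(d)<\infty.
\]
Choose $n_0$ so that the terms with $n\ge n_0$ sum to at most $\eps$. As $T$ is a contraction, telescoping gives $\|T^m\xi_{n_0}-\xi_{n_0+m}\|\le\eps$ for all $m$. Take $\zeta_m:=\xi_{n_0+m}$. \qed

\section{Proof of Theorem \ref{mixing}}\label{sec-mixing}

We use a system of similarities of critical dimension with random translation parts. The idea that such systems have many near overlaps, which can be counted by transversality, comes from the study of self-similar sets \cite{Ken,PSS}. We first construct an ergodic measure $\nu$, and then change the way in which its steps are counted.

Put $q:=5$, $\K:=\F_q((t))$ and $R:=\F_q[[t]]$. We write the product in $G$ as
\[
(y,m,e)(y',m',e')=(y+t^my',\,m+m',\,e+e').
\]
We identify $\K$ with the open normal subgroup $\{(y,0,0)\}$, so that $G/\K=\Z^3$. For $r\in\Z$, let $\lambda_r\in L^1(G)$ be the uniform probability on the compact open subgroup $t^rR$. The letter $C$ denotes absolute constants.

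Let $\Sigma:=\{0,1,2,3,4\}$. Put $e_0:=(0,0)$, and let $e_1,\ldots,e_4$ be the four unit vectors of $\Z^2$. For a parameter $c\in R^\Sigma$, chosen according to Haar measure, define
\[
g_s:=(c_s,1,e_s),\qquad \nu:=\frac1q\sum_{s\in\Sigma}\delta_{g_s}.
\]
For a word $w=w_1\cdots w_n$ of length $|w|=n$, put
\[
g_w:=g_{w_n}\cdots g_{w_1}=\Big(\sum_{i=1}^nt^{n-i}c_{w_i},\ n,\ e(w)\Big),\qquad e(w):=\sum_{i=1}^ne_{w_i}.
\]
The prefix of $w$ of length $i$ is denoted by $w|i$.

Write $w\sim_rw'$ if $g_w$ and $g_{w'}$ lie in the same left coset of $t^rR$, and abbreviate $\sim_0$ to $\sim$. Equivalent words have the same length. Appending or deleting a common suffix does not affect equivalence.

Suppose that distinct words $w,w'$ of equal length differ for the last time in position $j$. Then
\begin{equation}\label{equiv}
w\sim_rw'\iff e(w)=e(w')\ \text{ and }\ L_{w,w'}(c)\in t^{j+r}R,
\end{equation}
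where
\[
L_{w,w'}(c):=\sum_{k=0}^{j-1}t^k\big(c_{w_{j-k}}-c_{w'_{j-k}}\big).
\]
The coefficient of $c_{w_j}$ is a unit. By Lemma \ref{forms}(i), $L_{w,w'}(c)$ is Haar distributed in $R$.

Let $\omega\in\Sigma^\N$ have independent uniform letters, independent of $c$. Let $N_n^r$ be the size of the $\sim_r$-class of $\omega|n$. This is nondecreasing in $n$. Put $N_n:=N_n^0$.

\medskip
\noindent{\bf Claim 1:} For $n\ge2$ we have $\E N_n\ge C^{-1}\log n$ and $\E N_n^2\le C\log^2n$, where the expectations are over both $c$ and $\omega$.

\smallskip
\noindent{\bf Proof of claim:} We sort the words equivalent to $\omega|n$ by the last position $j$ at which they differ from it. By (\ref{equiv}),
\[
\E N_n=1+\sum_{j=1}^n\Prob\big(e(w)=e(w'),\ w_j\ne w_j'\big),
\]
where in the $j$-th term $w,w'\in\Sigma^j$ are independent and uniform. By Lemma \ref{lattice}(i) and (ii), this term lies between $C^{-1}/j$ and $C/j$ for $j\ge2$. So $\E N_n$ is of order $\log n$.

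Next, $q^n\E N_n^2$ is the expected number of ordered triples of equivalent words of length $n$. Triples with a repeated word contribute at most $3\E N_n$ to $\E N_n^2$.

For three distinct words, the two largest of the three last positions of disagreement coincide. At the cost of a factor $3$, we may assume that $w',w''$ last differ at $i$, and that $w$ last differs from both of them at $j\ge i$. Deleting the common suffixes, we obtain
\[
\E N_n^2\le3\E N_n+3\sum_{1\le i\le j\le n}Q_{ij},\qquad Q_{ij}:=q^{i+j}\,\Prob\big(A,\ w\sim w',\ w'|i\sim w''\big).
\]
Here $w,w'\in\Sigma^j$ and $w''\in\Sigma^i$ are uniform and independent of each other and of $c$. The event $A$ says that $w_j\ne w'_j$, that $w'_i\ne w''_i$ and, if $i=j$, that $w_j\ne w''_j$. It suffices to show that $Q_{ij}\le C/(ij)$.

On $A$, put $a:=w_j$, $b:=w'_j$, $L_1:=L_{w,w'}$ and $L_2:=L_{w'|i,w''}$. There is a unique $\kappa=\sum_l\kappa_lt^l\in R$ for which the form
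\[
L_3:=L_2-\kappa L_1
\]
does not involve $c_a$. Let $v$ be the largest integer $\le i$ such that $t^v$ divides all coefficients of $L_3$. Since $i\le j$, Lemma \ref{forms} gives, for fixed words,
\[
\Prob\big(L_1(c)\in t^jR,\ L_2(c)\in t^iR\big)=\Prob\big(L_1(c)\in t^jR,\ L_3(c)\in t^iR\big)=q^{-j-i+v}.
\]
Let $B$ be the event that $e(w)=e(w')$ and $e(w'')=e(w'|i)$. Then
\begin{equation}\label{Qij}
Q_{ij}=\E\big[q^v\,1_{A\cap B}\big]\le\Prob(B)+\sum_{k=1}^iq^k\,\Prob(A,\ v\ge k,\ B).
\end{equation}
Conditioning on $w'$ and using Lemma \ref{lattice}(i), we get $\Prob(B)\le C/(ij)$. If $i=j$, the three last letters are distinct on $A$. Then $v=0$ and we are done.

Let $i<j$. First reveal $w'_{i+1},\ldots,w'_j$. Then, in rounds $k=0,\ldots,i-1$, reveal the three letters
\[
(x,y,z):=(w'_{i-k},\,w''_{i-k},\,w_{j-k}).
\]
The letter $w'_{j-k}$ is known before round $k$. After round $k$ we know $L_1$, $L_2$ and $\kappa$ modulo $t^{k+1}$, and hence whether $A\cap\{v\ge k+1\}$ occurs. If $v\ge1$, then $c_{w'_i}-c_{w''_i}=\kappa_0(c_a-c_b)$ as linear forms over $\F_q$, so $\kappa_0=\pm1$.

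For $k\ge1$, the event $v\ge k+1$ requires that the coefficient of $t^k$ in $L_3$ vanish. Identify the variables $c_a$ and $c_b$. This removes the term containing $\kappa_k$, and leaves the necessary condition
\[
c_x-c_y-\kappa_0c_z=\text{a linear form determined before round }k.
\]
Two of the three terms on the left have the same sign. Once the third letter is chosen, the sum of these two terms is prescribed. As the characteristic is not $2$, the sum determines the two letters up to their order and the identification of $a$ with $b$. This leaves at most $4$ ordered pairs. So at most $4q$ of the $q^3$ triples pass round $k$, and
\[
\Prob(A,\ v\ge k)\le(4/q^2)^{k-1}\qquad(1\le k\le i).
\]

The event $A\cap\{v\ge k\}$ depends only on $w'$ and on the last $k$ letters of $w$ and of $w''$. Given these, Lemma \ref{lattice}(i) bounds the probability of $B$ by
\[
\frac{C}{(j-k+1)(i-k+1)}\le\frac{C(k+1)^2}{ij}.
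\]
Since $4/q<1$, inequality (\ref{Qij}) now gives $Q_{ij}\le C/(ij)$. This proves the claim.

\medskip
\noindent{\bf Claim 2:} There is a set $\Gamma\subseteq R^\Sigma$ of positive measure such that, for $c\in\Gamma$ and $r\in\Z$, we have $N_n^r\to\infty$ for almost every $\omega$.

\smallskip
\noindent{\bf Proof of claim:} By Claim 1 and the Paley--Zygmund inequality, the probability that $N_n\ge\frac12\E N_n$ is bounded away from $0$. As $N_n$ is nondecreasing, $N_n\to\infty$ with positive probability in $(c,\omega)$.

We use the following counting observation.
\begin{itemize}
\item[$(*)$] If every class in $\Sigma^n$ is divided into at most $Q$ parts, then at most a proportion $Q\delta$ of all words lie in a part whose size is less than $\delta$ times that of their class.
\end{itemize}
Fix $c$, let $E:=\{\omega:N_n(\omega)\to\infty\}$, and let $\sigma$ be the shift. Divide each $\sim$-class according to the first letter. By the formula for $g_w$, two equivalent words with the same first letter remain equivalent when that letter is deleted. Hence, by $(*)$,
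\[
N_{n-1}(\sigma\omega)\ge\delta N_n(\omega)
\]
outside a set of probability at most $q\delta$. Letting $n\to\infty$ and then $\delta\to0$, we see that $E\subseteq\sigma^{-1}E$ up to a null set. The shift is measure-preserving and ergodic, so $E$ has probability $0$ or $1$.

Let $\Gamma$ be the set of $c$ for which this probability is $1$. It has positive measure, and the claim holds for $r=0$. For $r<0$ we have $N_n^r\ge N_n$. For $r>0$, each $\sim$-class splits into at most $q^r$ classes of $\sim_r$, so $(*)$ and monotonicity give the claim again.

\medskip
\noindent{\bf Claim 3:} For almost every $c\in\Gamma$, the measure $\nu$ is ergodic.

\smallskip
\noindent{\bf Proof of claim:} Fix $r$. The function $\nu^n*\lambda_r$ is the mean of $q$ right translates of $\nu^n*\lambda_{r+1}$. As in Lemma \ref{convex}, we control the distance to the mean by the amount of norm that the averaging loses. This time we use the squared $L^2$-norm.

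Each left coset of $t^rR$ consists of $q$ cosets of $t^{r+1}R$. Accordingly, each $\sim_r$-class $U\subseteq\Sigma^n$ splits into parts $U_1,\ldots,U_q$, some of which may be empty. Up to normalization, the loss is
\[
V_n:=q^{-n}\sum_U\sum_{l=1}^q\Big(|U_l|-\frac{|U|}q\Big)^2
=q^{-n}\sum_{w,w'\in\Sigma^n}\Big(1_{w\sim_{r+1}w'}-\frac1q\,1_{w\sim_rw'}\Big).
\]
By (\ref{equiv}), a pair of distinct words contributes a term of mean zero in $c$ if its last disagreement $j$ satisfies $j+r\ge0$. There are at most $q^{n+|r|}$ other pairs. Thus $\E V_n\le q^{|r|}$. By Fatou's lemma, $\liminf_nV_n<\infty$ for almost every $c$.

Fix such a $c$ in $\Gamma$, and let $M\ge1$. At most $q^n/M$ classes have more than $M$ elements. Applying the Cauchy--Schwarz inequality to these classes, we get
\[
\|\nu^n*(\lambda_{r+1}-\lambda_r)\|_1=q^{-n}\sum_U\sum_l\Big||U_l|-\frac{|U|}q\Big|
\le2\,\Prob_\omega(N_n^r\le M)+\Big(\frac{qV_n}M\Big)^{1/2}.
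\]
The left side is nonincreasing in $n$. By Claim 2, and since $M$ is arbitrary, it tends to $0$.

So, for almost every $c\in\Gamma$, the space $J_\nu$ contains $(\lambda_r-\lambda_{r'})*\delta_g$ for all $r,r'\in\Z$ and $g\in G$. Let $h\in L^\infty(G)$ annihilate $J_\nu$. Then the mean of $h$ over the coset $(t^rR)g$ does not depend on $r$. Any two points of $\K g$ lie in one such coset when $r$ is sufficiently negative. Hence $h$ has the same mean over all these cosets inside $\K g$, and so it is almost everywhere constant on $\K g$.

Thus $h$ defines a bounded function on $\Z^3$, which is harmonic for the steps $(1,e_s)$. These steps generate $\Z^3$, so $h$ is constant by Lemma \ref{lattice}(iii). The Hahn--Banach theorem gives $J_\nu=L^1_0(G)$, which proves the claim.

\medskip
We now change the clock: a letter $0$ and its successor will count as a single step. Let
\[
\mathcal C:=\{1,\,2,\,3,\,4,\ 00,\,01,\,02,\,03,\,04\},\qquad \mu:=\sum_{w\in\mathcal C}q^{-|w|}\,\delta_{g_w}.
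\]
This is a probability measure, and it satisfies
\[
\delta_{1_G}-\mu=(\delta_{1_G}-\nu)*\big(\delta_{1_G}+\tfrac1q\delta_{g_0}\big).
\]
The last factor is invertible under convolution, by the Neumann series. Hence $J_\mu=J_\nu$; compare \cite{Wil} for such changes of measure. So $\mu$ is ergodic whenever $\nu$ is.

The images in $\Z^3$ of the atoms of $\mu$ are the nine distinct points $(1,e_s)$ with $s\ne0$ and $(2,e_s)$ with $s\in\Sigma$. Their differences generate $\Z^3$.

Suppose that $\mu$ is ergodic and is supported in a coset of a closed normal subgroup $N$. Since $\mu$ is adapted, $G/N$ has a dense cyclic subgroup and is therefore abelian. So $N$ contains the commutators $((t-1)y,0,0)$, which fill $\K$. The subgroup $N/\K$ contains the differences just mentioned, whence $N=G$. Thus $\mu$ is strictly aperiodic.

\medskip
\noindent{\bf Claim 4:} For almost every $c\in R^\Sigma$, the measure $\mu$ is not completely mixing.

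\smallskip
\noindent{\bf Proof of claim:} No codeword of $\mathcal C$ is a prefix of another. So we may identify a sequence of $n$ codewords with its concatenation, and $\mu^n=\sum_{w\in\mathcal C^n}q^{-|w|}\delta_{g_w}$. Put
\[
D_n:=\sum_{w,w'\in\mathcal C^n}q^{-|w|}\,1_{w\sim w'}.
\]
Deleting the final codewords that $w$ and $w'$ have in common, we obtain $D_n=1+\sum_{k=1}^n\Delta_k$. Here $\Delta_k$ is the same sum over the pairs $w,w'\in\mathcal C^k$ with different last codewords.

For such a pair, let $h$ be the number of letters in the longest common suffix. By (\ref{equiv}), the probability in $c$ that $w\sim w'$ is $q^{-|w'|+h}$ if $g_w$ and $g_{w'}$ have the same image in $\Z^3$. Otherwise it is $0$.

A nonzero letter always ends a codeword. If the common suffix had a nonzero letter before its last position, the remaining letters would be parsed identically in $w$ and $w'$, and the last codewords would agree. So all letters of the common suffix, except possibly the last, are $0$.

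The only codeword ending in $0$ is $00$. It follows that $h\le2i+3$, where $i$ is the largest integer such that, in both words, the last codeword is immediately preceded by $i$ copies of the codeword $00$.

Now choose the codewords of $w$ and $w'$ independently, with their weights. Each of the $2i$ prescribed codewords has probability $q^{-2}$. We apply Lemma \ref{lattice}(i), in $\Z^3$, to the first $k-i-1$ codewords of $w$. This gives
\[
\E\Delta_k\le\sum_{i=0}^{k-1}q^{2i+3}\,q^{-4i}\,C(k-i)^{-3/2}.
\]
The right side is summable in $k$. Hence $D:=\sup_nD_n$ is finite for almost every $c$.

For such a $c$, choose $r\ge1$ with $q^r\ge2D$, and put $E_n:=\bigcup_{w\in\mathcal C^n}g_w(t^rR)$. Then $(\mu^n*\lambda_r)(E_n)=1$. On the other hand, $g_{w'}(t^rR)$ meets $g_wR$ only if $w'\sim w$, and it then occupies a proportion $q^{-r}$ of that coset. Therefore
\[
(\mu^n*\lambda_0)(E_n)\le q^{-r}D_n\le\tfrac12.
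\]
The function $f:=\lambda_r-\lambda_0\in L^1_0(G)$ thus satisfies $\|\mu^n*f\|_1\ge1$ for all $n$. This proves the claim.

\medskip
Since $\Gamma$ has positive measure, some $c\in\Gamma$ satisfies the conclusions of both Claim 3 and Claim 4. The corresponding $\mu$ has all the required properties. \qed

\bigskip
\noindent{\bf Final remark on the two constructions:} Lemma \ref{convex} makes the orbit $T^nx$ asymptotically invariant under random elements whose supports generate a dense subgroup. This suffices for weak convergence. For norm convergence one needs more, because the orbit maps $g\mapsto\pi(g)T^nx$ need not be equicontinuous. In Section \ref{sec-iterates}, every element of the dense subgroup $D$ eventually fixes $\xi_n$, while $u$ keeps moving it. In Section \ref{sec-mixing}, paths that reach the same coset at possibly different times are counted by the divergent series $\sum1/j$. Requiring the times to agree adds one dimension and leads to the convergent series $\sum k^{-3/2}$. The examples leave open the iterates problem for compactly supported measures and the complete mixing problem for connected groups.

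\end{document}
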